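\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OPT}{\mathbf{OPT}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Bin}{Bin}

\title{Static Dictionaries Within One Word of Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Storing $n$ key-value pairs with distinct keys in $[U]$ and values in $[\sigma]$ takes at least $\OPT:=\log\binom Un+n\log\sigma$ bits. We give a static dictionary that occupies
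\[ \OPT+\tfrac12\log n+O(1) \]
bits and answers queries in worst-case constant time on a word RAM. It needs no shared hash function. Its only outside resource is a lookup table that is independent of the input. For $U,\sigma\le\poly n$, the table has $2^{(\log n)^\delta}$ bits, where $\delta>0$ is any constant.

The best previous dictionary, due to Hu, Liang, Yu, Zhang and Zhou, occupies $\OPT+\poly\log n$ bits and needs a lookup table and a random hash function of $n^\eps$ bits each. Thus the total redundancy drops from $n^\eps$ to $n^{o(1)}$ in the word RAM, and from $\poly\log n$ bits to less than one word in the cell-probe model. The new dictionary can also be built in near-linear expected time.
\end{abstract}

\section{Introduction}

A \defn{static dictionary} is built once from $n$ pairs $(x_i,v_i)$, with distinct keys $x_i\in[U]$ and values $v_i\in[\sigma]$. On a query $x$, it reports the value of $x$ or says that $x$ is absent. The case $\sigma=1$ is the \defn{membership} problem. By counting, every dictionary needs
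\[ \OPT:=\log\binom Un+n\log\sigma \]
bits, and the space it uses beyond this is its \defn{redundancy}. We ask how small the redundancy can be when queries take constant time.

Fredman, Koml\'os and Szemer\'edi~\cite{FKS84} obtained constant query time with $O(n)$ words. The redundancy was then brought down to $o(\OPT)$ by Brodnik and Munro~\cite{BM99}, to $o(n)$ by Pagh~\cite{Pag01}, and to $n/\poly\log n$ by \Patrascu~\cite{Pat08}. Yu~\cite{Yu20} reached $n^\eps$ with expected constant time. Hu, Liang, Yu, Zhang and Zhou~\cite{HLY25} reached $n^\eps$ with worst-case constant time, for $2n\le U\le\poly n$ and $\sigma\le\poly n$. Their dictionary has three costs beyond $\OPT$: $\poly\log n$ bits in the main structure, a fixed table of $n^\eps$ bits, and a random hash function of $n^\eps$ bits. In the cell-probe model, its redundancy is $\poly\log n$. To our knowledge, these are the best bounds known.

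We reduce the first two costs and remove the third.

\begin{theorem}\label{thm:main}
Fix a constant $\delta>0$. Let $w\ge\log(U\sigma)$ and $w^{13}\le n\le U/2$. In the word RAM with word size $w$, there is a static dictionary that stores any $n$ pairs in $\OPT+\frac12\log n+O(1)$ bits, given a lookup table of $O(2^{w^\delta})$ bits that depends only on $U,n,\sigma,w$, such that:
\begin{itemize}
\item The query algorithm is deterministic and takes constant time in the worst case.
\item The construction algorithm always succeeds and, given the table, takes expected time $n\poly(w)$.
\end{itemize}
\end{theorem}

The theorem allows universes far larger than $\poly n$. In the range of~\cite{HLY25}, it gives the following.

\begin{corollary}\label{cor:main}
Let $2n\le U\le\poly n$, $\sigma\le\poly n$ and $w=\Theta(\log n)$. Worst-case constant query time is possible with
\begin{itemize}
\item $\OPT+O(2^{(\log n)^\delta})$ bits in the word RAM, all tables included, for every constant $\delta>0$;
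\item $\OPT+\frac12\log n+O(1)$ bits in the cell-probe model.
\end{itemize}
\end{corollary}

For the first item, apply the theorem with a smaller $\delta$ and store the table. For the second, hardwire the table. Since $w\ge\log n$, the main structure fits in $\lceil\OPT/w\rceil+1$ words once $w$ is large, so it is at most one word longer than any encoding of the input. The near-linear construction time answers a question of~\cite{HLY25}. We do not prove that the term $\frac12\log n$ is necessary; see Section~\ref{sec:discussion}.

\subsection{Related Work}

Our framework is that of~\cite{HLY25}, who introduced \emph{augmented retrieval} as a way to store many variable-length structures together. Hu, Kuszmaul, Liang, Yu, Zhang and Zhou~\cite{HKL25} showed that constant-time retrieval of word-size values needs $\Omega(n)$ bits of redundancy on its own. They also gave randomized augmented retrieval structures that need a much shorter augmented array, and pointed out the analogy with catalytic computation~\cite{BCK14}. Our retrieval structure needs a longer array than either paper, but it is deterministic and exact.

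We also use the spillover representations and table-driven trees of \Patrascu~\cite{Pat08}, and the base conversion of Dodis, \Patrascu\ and Thorup~\cite{DPT10}. Nearly exact codes for small key sets were first given by Yu~\cite{Yu20}, with tables of size $n^\eps$. Our treatment of unbalanced inputs follows the ``compress or random'' principle of catalytic computation; see, e.g.,~\cite{CLMP25}.

In the bit-probe model, redundancy as small as ours is impossible with constantly many probes~\cite{Vio12a}. Dynamic dictionaries with constant operation time need at least linear redundancy~\cite{LLYZ23}.

\section{Technical Overview}\label{sec:overview}

The dictionary of~\cite{HLY25} hashes the keys into buckets of polylogarithmic size and encodes each bucket almost exactly. Each encoding is split into a long part of fixed length and a short part of variable length. Locating the variable parts by prefix sums would cost $n/\poly\log n$ bits~\cite{PV10}. They are therefore put into a retrieval structure, which is made fast by mixing it with the fixed parts. We keep this outline and make four changes.

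\subsection{The new ingredients}

\paragraph{Retrieval from a linear circuit.}
One can store $m$ field elements, attached to any $m$ out of $N$ positions, as the $m$ coefficients of an interpolating polynomial. This wastes nothing, but evaluation is slow. We therefore also store every gate of an FFT circuit that evaluates the polynomial, and at each gate we add in one symbol of the fixed parts. That symbol can be read back from the gate and its arguments, so the gates cost no space.

\paragraph{Two alphabets suffice.}
Let $p=n/U$. We charge each bucket its information content under the distribution in which every key is present independently with probability $p$. For \emph{every} input, the charges add up to $\OPT+\frac12\log n+O(1)$ or less. The charge is an affine function of the number of keys in the bucket. So we can choose two primes $P,Q$ such that adding one key amounts to replacing one base-$P$ symbol by one base-$Q$ symbol. Two retrieval structures then suffice, where~\cite{HLY25} needs one for each bucket size. As the total number of keys is $n$, their sizes are known in advance.

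\paragraph{Unbalanced buckets pay for themselves.}
Our buckets are fixed intervals of the universe. A bucket with far too many or too few keys can be stored in many fewer bits than its charge. The saving pays for keeping that bucket separately, with a pointer to it. No hash function is needed to balance the loads.

\paragraph{Smaller tables.}
A table of $2^{w^\delta}$ bits cannot be indexed by a constant fraction of a word. Inside a bucket, we therefore use tables only to decode the shapes of small trees, and handle the bits of the keys by arithmetic. The difficult case is a group of keys with long common prefixes. Each shared bit may be stored only once, yet a query must reassemble a whole prefix in constant time. We lay the bits out so that one multiplication does this. The layout leaves holes, and we fill them with bits of other keys.

\subsection{Conventions and tools}

Logarithms are to base $2$, and $[m]=\{0,\dots,m-1\}$. The word RAM has arithmetic (including multiplication and division), shifts and bitwise operations, so it handles $O(w)$-bit numbers in constant time. We assume that $w$ is sufficiently large, which excludes only finitely many instances. Exponents in $\poly(w)$ are absolute constants.

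Fix an integer $f$ with $2\le f\le w^{1/5}$, and let $t:=\lceil\log w/\log f\rceil$. A table is \defn{small} if it depends only on $U,n,\sigma,w,f$ and has $2^{O(f^4)}w^{O(f)}$ bits. We use four known results.

\begin{description}
\item[(T1)] \cite{DPT10} An array of $M$ symbols from $[A]$, with $M,A\le2^{O(w)}$, can be stored in $\lceil M\log A\rceil$ bits with constant-time access. This requires $O(w)$ precomputed words that depend only on $M$ and $A$. Encoding takes $M\poly(w)$ time.

\item[(T2)] \cite{FW93} The following take constant time, given $\poly(w)$ precomputed bits: finding the lowest set bit of a word; predecessor search among $\poly(w)$ fixed integers of $O(w)$ bits; and, for $r\le w^{1/5}$ fixed positions, extracting the bits of a word at these positions into known places of an $O(r^4)$-bit \emph{sketch}.

\item[(T3)] For $k\ge1$ keys of $O(w)$ bits, there is a dictionary of $O(k)$ words holding $O(1)$ words of data per key~\cite{FKS84}, and a minimal perfect hash function of $O(k+\log w)$ bits~\cite{HT01}. Both take constant time per query and expected time $k\poly(w)$ to build. On other keys, we stop the hash function at its time bound and check any answer against the stored key.

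\item[(T4)] \cite[Section 3.1]{TZ24} If $q$ is a sufficiently large power of $2$ and $qx^{0.6}\le y<x$, then $(x-y,x]$ contains a prime congruent to $1$ modulo $q$.
\end{description}

\section{Retrieval Data Structures}\label{sec:retrieval}

An \defn{augmented retrieval} structure stores values for a set $J\subseteq[N]$ of positions, together with an ordinary array. It may answer arbitrarily on positions outside $J$.

\begin{lemma}\label{lem:retrieval}
Let $Q\le2^{O(w)}$ be a prime with $Q\equiv1\pmod{2^w}$. Let $N=2^\nu$ with $1\le\nu\le w$, and let $N\nu(\nu+1)\le M\le2^{O(w)}$. For every $J\subseteq[N]$, values $(y_j)_{j\in J}$ in $\F_Q$ and array $a\in\F_Q^M$, there is an array of exactly $M+|J|$ elements of $\F_Q$ from which any $y_j$ with $j\in J$, and any entry of $a$, can be computed in constant time.

The query algorithm needs only $Q,N,M,|J|$ and $O(w)$ fixed field elements. The construction takes $M\poly(w)$ time.
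\end{lemma}

\begin{proof}
Fix a primitive $2^w$-th root of unity $\omega_w\in\F_Q$, and set $\omega_{k-1}:=\omega_k^2$. These are the fixed elements.

\emph{The circuit.} For inputs $z_0,\dots,z_{N-1}$, and for $0\le k\le\nu$, $r\in[N/2^k]$ and $j\in[2^k]$, define
\[ D_k(r,j):=\sum_{u<2^k}z_{r+uN/2^k}\,\omega_k^{uj}. \]
Then $D_0(r,0)=z_r$ and $D_\nu(0,j)=\sum_uz_u\omega_\nu^{uj}$. Separating even and odd $u$ gives
\[ D_{k+1}(r,j)=D_k(r,\,j\bmod2^k)+\omega_{k+1}^j\,D_k(r+N/2^{k+1},\,j\bmod2^k). \]
We multiply by $\omega_{k+1}^j$ using a chain of $\nu$ gates. The $i$-th gate multiplies by $\omega_{k+1}^{2^i}=\omega_{k+1-i}$ if bit $i$ of $j$ is set, and by $1$ otherwise. One more gate performs the addition. The circuit has $N\nu(\nu+1)$ gates. Each gate $g$ applies a linear form $\lambda_g$ to at most two arguments. The arguments and coefficients can be computed from the index of $g$ in constant time.

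\emph{The stored array.} Let $m=|J|$ and fix $z_u=0$ for $u\ge m$. Assign a different entry $a_g$ of $a$ to each gate $g$, and store the remaining entries as they are. Given $z_0,\dots,z_{m-1}$, let the value of an input be $z_u$, and define the values of the gates in topological order by
\[ T_g:=\lambda_g(\text{values of the arguments of }g)+a_g. \]
We store $z_0,\dots,z_{m-1}$ and all $T_g$, which makes $M+m$ elements in total. The displayed equation recovers $a_g$ from at most three of them.

By linearity, the value of the $j$-th output gate is $\sum_{u<m}z_u\omega_\nu^{uj}+c_j$, where $c_j$ depends only on $a$. The points $\omega_\nu^j$ are distinct. Hence there is a unique choice of $z_0,\dots,z_{m-1}$ for which this value equals $y_j$ for all $j\in J$. With that choice, $y_j$ is itself a stored element.

To construct the array, run the circuit with $z=0$ to find the $c_j$, perform one fast interpolation~\cite[Chapter 10]{GG13}, and run the circuit again.
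\end{proof}

\section{The Dictionary}\label{sec:dictionary}

We prove the following trade-off, assuming one lemma whose proof is given in Section~\ref{sec:ram}.

\begin{theorem}\label{thm:tradeoff}
Let $w\ge\log(U\sigma)$ and $w^{13}\le n\le U/2$. There is a dictionary of $\OPT+\frac12\log n+O(1)$ bits with worst-case query time $O(t^2)$, using a small table. Given the table, it can be built in expected time $n\poly(w)$.
\end{theorem}

Theorem~\ref{thm:main} follows by assuming $\delta\le1$ and taking $f=\lfloor w^{\delta/5}\rfloor$.

\paragraph{Buckets and slots.}
Let $p:=n/U\le1/2$ and $\theta:=\sigma(1-p)/p\in[1,2^w]$. Let $V=2^b$ be the power of two with $w^{12}\le pV<2w^{12}$; note that $V\le U$. Put
\[ b_0:=\lceil c\log w\rceil,\qquad h:=\max(0,\,b-b_0), \]
where $c$ is an absolute constant fixed in Section~\ref{sec:ram}. Round the universe size up to a multiple of $2^h$, and cut the universe into \defn{slots} of $2^h$ consecutive keys. Group the slots into $L$ consecutive \defn{buckets}. Bucket $i$ covers $V_i$ possible keys, where $V_i=V$ except for the last bucket, which has $V\le V_i<2V$. Thus $w^{12}\le pV_i<4w^{12}$, and each bucket has $\poly(w)$ slots. Let $s_i$ be the number of input keys in bucket $i$.

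\paragraph{Charges.}
The \defn{charge} of bucket $i$, when it holds $s$ keys, is
\[ I_i(s):=s\log\frac\sigma p+(V_i-s)\log\frac1{1-p}=s\log\theta+V_i\log\frac1{1-p}. \]
The second expression shows that $I_i(s)\ge pV_i\ge w^{12}$. Writing $\beta_i(s):=\Pr[\Bin(V_i,p)=s]$, we have
\begin{equation}\label{eq:charge}
\binom{V_i}s\sigma^s=\beta_i(s)\,2^{I_i(s)}.
\end{equation}
Rounding up the universe adds at most $2p(2^h-1)\le2$ to the total charge. Stirling's formula gives $\Pr[\Bin(U,p)=n]=\Omega(1/\sqrt n)$. So, for every input,
\begin{equation}\label{eq:total}
\sum_iI_i(s_i)\le\OPT-\log\Pr[\Bin(U,p)=n]+2\le\OPT+\tfrac12\log n+O(1).
\end{equation}
It remains to store the input in $\sum_iI_i(s_i)+O(1)$ bits.

\subsection{Encoding of a bucket}

A \defn{typed code} for a finite set $X$ consists of a set of \defn{types}, a length $\ell(a)$ for each type $a$, and an injection from $X$ into $\bigsqcup_a\{a\}\times\{0,1\}^{\ell(a)}$. Its \defn{volume} is $\sum_a2^{\ell(a)}$. A query algorithm is given the type, and can read any $O(w)$ consecutive bits of the string in one step.

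\begin{lemma}\label{lem:bucket}
Let $w^{10}\le s\le\min(V_i,w^{16})$. The possible contents of bucket $i$ with $s$ key-value pairs have a typed code with $\poly(w)$ types and volume at most $(1+2^{-w})\binom{V_i}s\sigma^s$. With a small table, queries take $O(t^2)$ time and encoding takes expected time $\poly(w)$.
\end{lemma}

To rewrite a string in other alphabets, we use a chain of information carriers as in~\cite{DPT10}. We include the proof because our alphabets are not all equal.

\begin{lemma}\label{lem:rebase}
Let $r\le\poly(w)$, let $2^{4w+2}\le Y_1,\dots,Y_r\le2^{O(w)}$, and let $Y=\prod_jY_j$. Suppose that $2^{2w+1}\le2^\ell/Y\le2^{O(w)}$. Then an $\ell$-bit string can be represented by symbols $y_j\in[Y_j]$ and a \defn{spill} in $[K]$, where $K\le(1+2^{-w})2^\ell/Y$. Any $O(w)$ consecutive bits can be computed in constant time from the spill and $O(1)$ symbols, using a table of $\poly(w)$ bits.
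\end{lemma}

\begin{proof}
Set $C_0=1$. For $j=1,\dots,r$, let $m_j=\lfloor Y_j/C_{j-1}\rfloor$, let $k_j$ be least with $2^{k_j}\ge2^{2w}m_j$, and let $C_j=\lceil2^{k_j}/m_j\rceil$. Inductively, $m_j\ge2^{2w}$ and $2^{2w}\le C_j\le2^{2w+1}$. The two roundings therefore give
\[ 1\le\frac{C_jY_j}{C_{j-1}2^{k_j}}\le(1+2^{-2w})^2. \]
Multiplying over $j$, with $k=\sum_jk_j$, we get $1\le C_rY/2^k\le1+2^{-w}$. In particular, $2^k\le2^{2w+1}Y\le2^\ell$.

Cut the first $k$ bits of the string into chunks $x_j$ of $k_j$ bits. Starting from $c_0=0$, put
\[ y_j:=c_{j-1}m_j+(x_j\bmod m_j)\in[Y_j],\qquad c_j:=\lfloor x_j/m_j\rfloor\in[C_j]. \]
The spill consists of $c_r$ and the last $\ell-k$ bits. Its range is $K=C_r2^{\ell-k}\le(1+2^{-w})2^\ell/Y$. The chunk $x_j$ is determined by $y_j\bmod m_j$ and $c_j$. We have $c_j=\lfloor y_{j+1}/m_{j+1}\rfloor$ for $j<r$, and $c_r$ is in the spill. Each chunk has $\Theta(w)$ bits. The table lists the parameters and the chunk containing each position.
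\end{proof}

\subsection{Writing buckets in two alphabets}

Apply (T4) with $q=2^w$ and $y=2^{-3w}x$, once for $x=2^{20w}$ and once for $x=\theta2^{20w}$. This gives primes $P,Q\equiv1\pmod{2^w}$ in $[2^{19w},2^{21w}]$ with
\begin{equation}\label{eq:primes}
Q/P=\theta\,\bigl(1\pm O(2^{-3w})\bigr).
\end{equation}
Let $\Delta:=w^8$, $F:=8\Delta w^2$ and $B_i:=\lfloor pV_i\rfloor$. Call bucket $i$ \defn{balanced} if $|s_i-B_i|\le\Delta$.

\begin{lemma}\label{lem:normal}
There are integers $A_i\le2^{O(w)}$ and $F\le F_i\le\poly(w)$, depending on $i$ only through $V_i$, with the following property. A balanced bucket with $s=B_i-\Delta+\xi$ keys, $0\le\xi\le2\Delta$, can be represented by
\begin{itemize}
\item a header in $[A_i]$, which determines $\xi$;
\item $F_i$ fixed and $2\Delta-\xi$ variable symbols in $[P]$;
\item $F$ fixed and $\xi$ variable symbols in $[Q]$.
\end{itemize}
Queries take $O(t^2)$ time with a small table, and
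\[ \log A_i+(F_i+2\Delta-\xi)\log P+(F+\xi)\log Q\le I_i(s)+O(2^{-w}). \]
\end{lemma}

\begin{proof}
Put $Y(\xi):=P^{F_i+2\Delta-\xi}Q^{F+\xi}$ and $R(\xi):=2^{I_i(B_i-\Delta+\xi)}/Y(\xi)$. Since $R(\xi+1)/R(\xi)=\theta P/Q$, equation~\eqref{eq:primes} gives
\[ R(\xi)=(1\pm2^{-w})R(0)\qquad\text{for }0\le\xi\le2\Delta. \]
Choose $F_i$ as large as possible subject to $R(0)\ge2^{6w}$. Then $R(0)\le2^{26w}$. The choice $F_i=F$ would give $\log Y(0)=O(w^{11})$, while the charge is at least $w^{12}$. Hence $F_i\ge F$. The charge is $\poly(w)$, and so is $F_i$.

Consider a value of $\xi$ and a type $a$ of the code that Lemma~\ref{lem:bucket} gives for $s=B_i-\Delta+\xi$. Pad its string with zeros, if needed, to length $\lceil\log Y(\xi)\rceil+2w+1$. Lemma~\ref{lem:rebase} turns the string into the required symbols and a spill with range
\[ K_{\xi,a}\le(1+2^{-w})\bigl(2^{\ell(a)}/Y(\xi)+2^{2w+2}\bigr). \]
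Give each pair $(\xi,a)$ its own interval of $K_{\xi,a}$ header values, and let $A_i$ be the total length of the intervals. The header is the point of the appropriate interval specified by the spill. There are $\poly(w)$ intervals, so predecessor search (T2) recovers $\xi$, $a$ and the spill in constant time.

By the volume bound and~\eqref{eq:charge},
\[ A_i\le(1+2^{-w})^2\sum_\xi\beta_i(B_i-\Delta+\xi)R(\xi)+2^{2w}\poly(w)\le\bigl(1+O(2^{-w})\bigr)R(0). \]
Therefore $A_iY(\xi)\le(1+O(2^{-w}))2^{I_i(s)}$, as claimed.
\end{proof}

\subsection{Putting everything together}

We first show that an unbalanced bucket costs much less than its charge.

\begin{claim}\label{clm:alone}
Given $s=s_i$, bucket $i$ can be stored on its own with query time $O(t^2)$. This takes at most $I_i(s)+O(\log w)$ bits if the bucket is balanced, and at most $I_i(s)-\Omega(w^4)$ bits otherwise.
\end{claim}

\begin{proof}
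If $w^{10}\le s\le w^{16}$, write down the type and string from Lemma~\ref{lem:bucket}. By~\eqref{eq:charge}, this takes at most $I_i(s)+\log\beta_i(s)+O(\log w)$ bits. For an unbalanced bucket, the Chernoff bound gives $\beta_i(s)\le2^{-\Omega(\Delta^2/w^{12})}=2^{-\Omega(w^4)}$.

If $s<w^{10}$, use the dictionary of (T3). It has $O(w^{11})$ bits, whereas $I_i(s)\ge w^{12}$.

If $s>w^{16}$, cut the bucket into $w^{14}$ intervals of length at most $\lceil V_i/w^{14}\rceil$. For each interval, store a pointer, its number of keys, a minimal perfect hash function, and an array with the offset and value of each key. This takes
\[ s\bigl(\log(\sigma V_i/w^{14})+O(1)\bigr)+O(w^{15}) \]
bits. Since $I_i(s)\ge s\log(\sigma/p)\ge s\log\bigl(\sigma V_i/(4w^{12})\bigr)$, we save at least $s$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
The first bit of the dictionary says whether all buckets are balanced.

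\emph{Case 1: all buckets are balanced.} Represent each bucket by Lemma~\ref{lem:normal}, with $\xi_i=s_i-B_i+\Delta$. Let $N=2^\nu$ be the least power of two that is at least $2\Delta L$. Then $N<4\Delta L\le2^w$, and $N\nu(\nu+1)\le LF$.

Apply Lemma~\ref{lem:retrieval} over $\F_Q$. The array $a$ consists of the fixed $Q$-symbols of all buckets. The $j$-th variable $Q$-symbol of bucket $i$ is the value at position $2\Delta i+j$. Do the same over $\F_P$. Each resulting array has exactly as many elements as there are symbols in that alphabet. Store these two arrays, and the array of the first $L-1$ headers, using (T1). Store the last header in binary.

The numbers of variable symbols are
\[ \sum_i\xi_i=n-\sum_i(B_i-\Delta)\qquad\text{and}\qquad2\Delta L-\sum_i\xi_i. \]
Neither depends on the input. So all lengths and addresses, and the constants of (T1), can be kept in the table. By Lemma~\ref{lem:normal}, the space used is at most
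\[ \sum_iI_i(s_i)+O(L2^{-w})+O(1)=\sum_iI_i(s_i)+O(1). \]
A query finds its bucket by division and reads the header. It then knows which variable symbols exist, and can obtain any symbol of the bucket in constant time. So it takes $O(t^2)$ time.

\emph{Case 2: there are $k\ge1$ unbalanced buckets.} Set these aside, together with the last bucket, and store each by Claim~\ref{clm:alone}. Let $L'$ buckets remain. Number them by $[L']$ as follows. A remaining bucket with index below $L'$ keeps its index. The others, of which there are at most $k+1$, take the vacated indices. A dictionary (T3) of $O(k)$ words records the changed indices, as well as the address and number of keys of each bucket set aside.

Store the remaining buckets, if any, as in Case 1. The lengths of the arrays now depend on the input. We store these lengths, the addresses of the arrays and the constants of (T1) explicitly, in $O(w^2)$ bits. The total is at most
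\[ \sum_iI_i(s_i)+O(w^2+kw)-\Omega(kw^4)\le\sum_iI_i(s_i). \]
A query makes one additional dictionary lookup.

In both cases,~\eqref{eq:total} gives the space bound. There are at most $n$ buckets, and all arrays have length $n\poly(w)$, so the construction takes expected time $n\poly(w)$. It uses random bits only to find the structures of (T3), whose descriptions have been counted in the space.
\end{proof}

\section{Encoding a Bucket with Small Tables}\label{sec:ram}

This section proves Lemma~\ref{lem:bucket}.

\subsection{Combining typed codes}

A typed code is \defn{exact} if its injection is a bijection. Discarding some types of an exact code gives an exact code for a subset. We let each type carry up to three nonnegative integer \defn{counters}, such as the number of keys in the object it describes.

Every object below has $\poly(w)$ keys and can be described in $\poly(w)$ bits. Hence all counters, and all lengths in exact codes, are bounded by one fixed polynomial in $w$. The next lemma then keeps the number of types below one fixed polynomial, however often it is applied.

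\begin{lemma}\label{lem:merge}
An exact code with $w^{O(f)}$ types can be turned into an exact code for the same set with $\poly(w)$ types and the same counters. The new string is the old string preceded by a prefix of $O(w)$ bits. A table of $w^{O(f)}$ bits maps the new type and the prefix to the old type.
\end{lemma}

\begin{proof}
Group the old types by their counters and length. There are $\poly(w)$ groups. Split each group into parts whose sizes are distinct powers of two. The parts are the new types. For a part of size $2^\lambda$, the prefix is the $\lambda$-bit index of the old type within the part. We have $\lambda=O(f\log w)=O(w)$.
\end{proof}

\begin{lemma}\label{lem:sequence}
Suppose that $X_1,\dots,X_r$, with $r\le\poly(w)$, have exact codes with $\poly(w)$ types. Then $X_1\times\dots\times X_r$ has an exact code with $\poly(w)$ types, whose counters are the sums of those of the components. The string of each component is a contiguous substring. With a table of $w^{O(f)}$ bits, each of the following takes $O(t)$ time:
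\begin{itemize}
\item given $i$, find the type and location of component $i$, and the sum of any counter over the earlier components;
\item given a counter and an integer $j$, find the first component at which the running sum of that counter exceeds $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put the components at the leaves of an $f$-ary tree of depth $O(t)$. At an internal node, take the tuple of the children's types as a type, concatenate their strings, and apply Lemma~\ref{lem:merge}. For each tuple, the table also stores the offsets of the children, the prefix sums of their counters, and the child responsible for each value of $j$. Both operations walk down the tree in constant time per level.
\end{proof}

\subsection{Slots with several keys}

We identify a key in a slot with its $h$-bit offset. Read from the least significant bit, the offset is a root-to-leaf path in a complete binary tree. For a set $T$ of keys, let $n_v$ be the number of keys below node $v$, and define the \defn{overlap} of $T$ to be $\sum_v\lfloor n_v/2\rfloor$.

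The code for $T$ will have holes. We fill them using arbitrary $w$-bit strings, called \defn{guests}, which are stored together with $T$. Let $\kappa:=\lceil\log_f(5w)\rceil=O(t)$.

\begin{lemma}\label{lem:slot}
For $0\le k\le\kappa$ and $0\le\eta\le h$, there is a family $\mathcal T(k,\eta)$ of subsets of $\{0,1\}^\eta$ of size at most $f^k$, which includes all such subsets with overlap at most $2w$. Each $T$ in the family has a number $g(T)\le2k|T|$, and the following holds.

The pairs consisting of a set $T\in\mathcal T(k,\eta)$ and a list of $g(T)$ guests have an exact code with $\poly(w)$ types and counters $|T|$ and $g(T)$. With a small table, one can in $O((k+1)t)$ time read any guest, or test whether $x\in T$ and, if so, return its index in a numbering of $T$ by $[|T|]$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ there are two types and no guests: the empty set has the empty string, and a single key is written out in $\eta$ bits. For $k\ge1$, sets of size at most $f^{k-1}$ are treated as at level $k-1$. So let $f^{k-1}<|T|\le f^k$.

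\emph{The skeleton.} Call a node \emph{heavy} if more than $f^{k-1}$ keys lie below it. The heavy nodes form a subtree containing the root, called the \emph{skeleton}. It has $r<f$ leaves, all at depth less than $\eta$. An edge of the skeleton is \emph{forced} if its upper end has two heavy children, and \emph{free} otherwise. The \emph{shape} is the skeleton with the $0/1$ labels of its free edges erased. There are $w^{O(f)}$ shapes. Number the leaves so that their depths satisfy $e_1\ge\dots\ge e_r$, breaking ties in a way fixed by the shape.

The keys are divided among \emph{parts}. For each free edge, the part is the set below the other child of its upper end. For each leaf, the part is the pair of sets below its two children, and these have more than $f^{k-1}$ keys in total. Each individual set has at most $f^{k-1}$ keys. Conversely, any shape, any labels for its free edges, and any parts obeying these size conditions determine a set with exactly that skeleton.

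We put $T$ in $\mathcal T(k,\eta)$ if $\sum_ie_i\le2w$ and all the sets in its parts belong to the families of level $k-1$. Every leaf has at least two keys below it, so a node above $j$ leaves contributes at least $j$ to the overlap. Hence $\sum_ie_i$ is at most the overlap. By induction, all sets with overlap at most $2w$ are included.

There are $O(w)$ parts. For each shape, we encode the sequence of parts by Lemma~\ref{lem:sequence}. The pair at a leaf is itself encoded by Lemma~\ref{lem:sequence}, discarding the types with too few keys.

\emph{The frame.} We store the labels of the free edges in a string $\phi$ made of $r$ rows. Let $\gamma=\lceil\log f\rceil$, $o_1=0$ and $o_{i+1}=o_i+e_i+\gamma$. Row $i$ occupies positions $o_i,\dots,o_{i+1}-1$, so $\phi$ has $O(w)$ bits. A free edge from depth $d$ to depth $d+1$ is assigned to the least $i$ such that leaf $i$ lies below it. Its label is stored at position $o_i+d$.

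The unused positions can be partitioned into at most $3r$ intervals of length at most $w$, the \emph{holes}. Indeed, each row may begin with a hole, covering the edges it shares with earlier rows and the forced edge on which it leaves them. Each row ends with a hole of length $\gamma$. The remaining holes are single forced edges, one for each of the $r-1$ branching nodes.

Each hole receives one guest. The first bits of the guest fill the hole, and its other bits are stored after $\phi$. We let $g(T)$ be the number of holes plus the number of guests in the parts. As $r\le|T|/2$, we have $g(T)\le2k|T|$.

The string for $T$ consists of $\phi$, the leftover bits of these guests, and the string of the parts. Its type is the shape together with the type of the parts; we keep only types with at most $f^k$ keys. Every string of the right length occurs, so this code is exact. We add the types of level $k-1$ and apply Lemma~\ref{lem:merge}.

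\emph{Reading a path.} We claim that the path to leaf $j$ can be computed from $\phi$ in constant time. The labels of its free edges lie in rows $i\le j$. Let $\phi_j$ be the integer obtained from $\phi$ by masking out all other positions, and compute
\begin{equation}\label{eq:fold}
y:=\Bigl\lfloor\phi_j\cdot\sum_{i'\le j}2^{-o_{i'}}\Bigr\rfloor\bmod2^{e_j}.
\end{equation}
This takes one multiplication, one shift and one mask, with constants from the table. A set bit of $\phi_j$ at position $o_i+d$, where $d<e_j$, contributes $2^{d+o_i-o_{i'}}$ for each $i'\le j$.
\begin{itemize}
\item If $i'=i$, the contribution is $2^d$.
\item If $i'<i$, then $o_i-o_{i'}\ge e_{i'}\ge e_j$, so the contribution is a multiple of $2^{e_j}$.
\item For fixed $i'$, the bits with $i<i'$ all lie below position $o_{i'}-\gamma$. Together they contribute less than $2^{-\gamma}$. Summed over all $i'$, this is less than $1$, and the floor removes it.
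\end{itemize}
Thus $y$ has the label of each free edge at its correct depth, and zeros elsewhere. The labels of the forced edges depend only on the shape and $j$, and we insert them with a bitwise OR.

\emph{Queries.} On a query $x$, first recover the old type by Lemma~\ref{lem:merge}. If it belongs to level $k-1$, recurse. Otherwise we know the shape. As in a Patricia trie~\cite{Mor68}, let $j$ be the leaf reached by following the bits of $x$ at branching nodes only. This depends on fewer than $f$ bits of $x$. So $j$ can be found from a sketch (T2) and a table with $2^{O(f^4)}$ entries for this shape.

Compute the path to leaf $j$ and compare it with the low $e_j$ bits of $x$. If they agree, $x$ falls in the part of leaf $j$, and its next bit selects one of the two sets. If not, the lowest differing bit corresponds to a free edge, by the choice of $j$, and $x$ falls in the part of that edge. We locate the set by Lemma~\ref{lem:sequence} and recurse on the remaining bits of $x$. The index of $x$ is its index in that set plus the number of keys in earlier sets.

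Guests are numbered with those of the frame first. A guest of the frame is read from two places specified by the shape. Any other guest is found by searching on the guest counter and recursing. In both kinds of query, each level takes $O(t)$ time. The tables for all $k$, $\eta$ and shapes together are small.
\end{proof}

\subsection{The whole bucket}

\begin{proof}[Proof of Lemma~\ref{lem:bucket}]
Splitting $[\sigma]$ according to the binary expansion of $\sigma$ gives an exact code for one value, with at most $w+1$ types. Lemma~\ref{lem:sequence} then gives an exact code for $[\sigma]^s$. So it suffices to encode the key set $S$ with volume at most $(1+2^{-w})\binom{V_i}s$, in such a way that a query for a member returns its index in a numbering of $S$ by $[s]$. We then list the values in that order, pair the two types and concatenate the two strings. The volumes multiply.

Let $Z=V_i/2^h$ be the number of slots, and let $\Lambda$ be the sum of the overlaps of all slots. We use different types according to the size of $\Lambda$.

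\emph{Small overlap: $\Lambda\le2w$.} Call a key \emph{single} if it is alone in its slot. At most $3\Lambda\le6w$ keys are not single, and each slot has at most $5w\le f^\kappa$ keys.

Describe each slot as empty, as holding a single key, or as holding a set from $\mathcal T(\kappa,h)$ of size at least two, together with its guests. The first two cases have empty strings. In the third we use Lemma~\ref{lem:slot}. Combine the $Z$ slots by Lemma~\ref{lem:sequence}, with counters for the number of keys, the number $u$ of single keys and the number $g$ of guests. Keep only the types with $s$ keys and $uh\ge gw$.

The offsets of the single keys have not been stored yet. Concatenate them, in slot order, into a string of $uh$ bits. Use its first $gw$ bits as the guests, and append the other $uh-gw$ bits to the code. This is a bijection between the codewords and a family of $s$-element sets. Its volume is therefore at most $\binom{V_i}s$.

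The family contains every $S$ with $\Lambda\le2w$. To see this, suppose $g>0$. Then some slot has two keys, so $h\ge1$, and
\[ gw\le12\kappa w^2\le s-6w\le uh. \]

A query locates its slot by Lemma~\ref{lem:sequence}. If the slot has several keys, it applies Lemma~\ref{lem:slot}. If the slot has a single key, the counter $u$ gives the position of its offset. These $h\le w$ bits lie in at most two guests and the appended string. The key counter gives the index. The total time is $O(t^2)$.

\emph{Large overlap: $\Lambda>2w$.} Here $h\ge1$, so $2^{b_0}\le Z<2^{b_0+1}$. We show that these sets are compressible enough to share one short type.

In each slot, process the tree from the bottom up, and match two keys whenever two unmatched keys lie below the current node. Then exactly $\lfloor n_v/2\rfloor$ pairs lie below each node $v$, and each slot has at most one unmatched key. Let $q\ge1$ be the number of pairs. A pair whose offsets have a longest common prefix of length $d$ lies below $d+1$ nodes, so
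\[ \sum_{\text{pairs}}(d+1)=\Lambda. \]
We store the following.
\begin{enumerate}
\item The set of slots with an unmatched key, encoded by Lemma~\ref{lem:sequence}, and then the offsets of these keys in order. Apart from its type, this takes at most $\log\binom Z{s-2q}+(s-2q)h$ bits.
\item For each pair, a record with its slot, the number $d$, the common prefix and the two suffixes. It takes $b_0+1+\lceil\log w\rceil+2h-d$ bits.
\item A minimal perfect hash function (T3) for the $2q$ matched keys. For each hash value, we store a pointer to the record and one bit choosing the suffix. Since $q\le w^{16}$ and a record has $O(w)$ bits, a pointer needs at most $18\log w$ bits.
\item At the front, $O(\log w)$ bits giving $q$, the type from item 1, and the location of each item.
\end{enumerate}
A query checks both the unmatched keys and the matched keys, in $O(t)$ time. The unmatched keys are numbered by slot, and the matched keys follow in the order of their hash values. The total length is at most
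\[ \log\binom Z{s-2q}+sh+qb_0+c_0\,q\log w-\Lambda+O(\log w), \]
where $c_0$ is an absolute constant that does not depend on $c$. On the other hand, counting only sets with at most one key per slot gives
\[ \binom{V_i}s\ge\binom Zs2^{sh}\ge\binom Z{s-2q}2^{sh}\Bigl(\frac{Z-s}s\Bigr)^{2q}\ge\binom Z{s-2q}2^{sh}\Bigl(\frac{2^{b_0-1}}{w^{16}}\Bigr)^{2q}. \]
We now fix $c:=c_0+34$, so that $b_0+c_0\log w\le2(b_0-1-16\log w)$. The length is then at most
\[ \log\binom{V_i}s-\Lambda+O(\log w)\le\Bigl\lfloor\log\binom{V_i}s\Bigr\rfloor-w. \]
Pad all these encodings to the length on the right. They form one type, of volume at most $2^{-w}\binom{V_i}s$.

Adding the two volumes gives the required bound. For encoding, we also tabulate the inverses of the maps in Lemma~\ref{lem:merge}. A bucket is then encoded from the bottom up in expected time $\poly(w)$.
\end{proof}

\section{Discussion and Open Questions}\label{sec:discussion}

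The ideal dictionary would use $\OPT+O(1)$ bits, constant time and no table. Our result falls short of this in two ways.

\paragraph{The last half word.}
The term $\frac12\log n$ enters only through~\eqref{eq:total}. It is the cost of treating the keys as independent when their number is known to be exactly $n$. We do not know whether it can be avoided. The question is tied to sampling, by an observation of Viola~\cite{Vio12b}. If a membership structure has redundancy $R$, then running its queries on a uniformly random memory produces each $n$-element set with probability at least $2^{-R}/\binom Un$. Constant redundancy would thus give a sampler that makes $O(1)$ word probes per output bit and has constant overlap with the uniform distribution on a Hamming slice. Lower bounds for sampling slices are known for bit probes~\cite{Vio12b,KOW24}, but they do not cover adaptive probes to words.

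\paragraph{Polylogarithmic tables.}
Taking $f=2$ in Theorem~\ref{thm:tradeoff} gives, for $w=\Theta(\log n)$, a word RAM dictionary with $\OPT+\poly\log n$ bits in total and query time $O((\log\log n)^2)$. Can the same space be achieved with constant time? Outside Lemma~\ref{lem:bucket}, our construction uses only $\poly(w)$ bits of tables. So it would be enough to prove that lemma with constant query time and a table of $\poly(w)$ bits.

\end{document}
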